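\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\cL{\mathcal{L}}
\def\cC{\mathcal{C}}
\def\cP{\mathcal{P}}
\def\Id{\mathrm{Id}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Ideal MHD solutions as limits of smooth unforced flows]{Dissipative solutions of ideal MHD as limits of smooth unforced flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on the three-torus, every weak solution of ideal MHD with a frozen-in magnetic field and non-increasing energy is a strong limit of smooth solutions of viscous, resistive MHD. No external force is used. The theorem covers H\"older continuous convex integration solutions that dissipate energy and have non-zero magnetic helicity. It also shows that the ideal limits of smooth solutions with vanishing limit magnetic field are exactly the $L^2$-continuous weak solutions of the Euler equations with non-increasing energy. These results follow from an $h$-principle for the ideal limit at large magnetic Prandtl number.
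\end{abstract}

\maketitle

\section{Introduction}

The equations of magnetohydrodynamics (MHD) describe a conducting fluid together with the magnetic field that it carries. On the torus $\T^3=\R^3/\Z^3$ and a time interval $I=[0,T]$, the velocity $u$, the magnetic field $b$ and the total pressure $p$ of an incompressible fluid satisfy
\begin{align}
&\partial_t u+\dive(u\otimes u-b\otimes b)+\nabla p=\nu\Delta u, \label{MHD1}\\
&\partial_t b=\curl(u\times b)+\mu\Delta b, \label{MHD2}\\
&\dive u=\dive b=0. \label{MHD3}
\end{align}
Here $\nu$ is the viscosity and $\mu$ the resistivity, and \emph{ideal MHD} is the case $\nu=\mu=0$. The energy $\mathcal E(t)=\frac12\int(|u|^2+|b|^2)\,dx$ of a smooth solution decreases at the rate $\int(\nu|\nabla u|^2+\mu|\nabla b|^2)\,dx$. In a turbulent plasma this rate is expected to remain positive as $\nu,\mu\to0$, whereas the magnetic helicity is expected to be conserved \cite{Tay}.

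Convex integration has produced many weak solutions of ideal MHD which conserve magnetic helicity but not energy. Bounded ones were constructed by Faraco, Lindberg and Sz\'ekelyhidi \cite{FLS1,FLS2}, and H\"older continuous ones with non-zero helicity by Enciso, Pe\~nafiel-Tom\'as and Peralta-Salas \cite{EPP}. Giardi and Sz\'ekelyhidi \cite{GS} have recently reached every H\"older exponent below $1/3$. We ask whether such solutions can be reached from \eqref{MHD1}--\eqref{MHD3}, using the notions of convergence of Faraco and Lindberg \cite{FL}.

\begin{defin}
Let $(u_j,b_j)$ be smooth solutions of \eqref{MHD1}--\eqref{MHD3} on $\T^3\times I$ with positive coefficients $\nu_j,\mu_j\to0$. We call $(u,b)$ their \emph{ideal limit} if $(u_j,b_j)\to(u,b)$ in $L^\infty(I;L^2)$. We call it their \emph{weak ideal limit} if the convergence is weak-$*$ in $L^\infty(I;L^2)$ and the initial data converge weakly in $L^2$.
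\end{defin}

By weak-strong uniqueness, each $(u_j,b_j)$ is the only Leray--Hopf solution with its initial datum. Faraco and Lindberg \cite{FL} proved Taylor's conjecture that weak ideal limits of Leray--Hopf solutions conserve magnetic helicity, and they pointed to the conditions for the validity of the ideal limit as a basic open problem. Their theorem excludes the weak solutions of Beekie, Buckmaster and Vicol \cite{BBV}.

In the positive direction, Buckmaster and Vicol \cite{BV} obtained all H\"older continuous Euler flows as limits of weak solutions of the Navier--Stokes equations, and Li, Zeng and Zhang \cite{LZZ} proved an analogue for MHD. In those works the approximating solutions are themselves built by convex integration and are not required to be Leray--Hopf solutions. Classical solutions with anomalous dissipation were constructed in \cite{BDL,CP}, among other works, with the help of external forces. Here the approximating solutions are smooth and unforced, and the limit is prescribed in advance.

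\vspace{0.3cm}
We work with the relaxation of ideal MHD used in \cite{EPP,GS}, in which the induction equation is kept exact.

\begin{defin}\label{def:sub}
A \emph{subsolution} is a triple $(u,b,\tau)$ of smooth maps on $\T^3\times I$, with $\tau$ a symmetric matrix field, such that for some smooth $p$
\begin{equation}\label{sub}
\begin{aligned}
&\partial_t u+\dive(u\otimes u-b\otimes b)+\nabla p=\dive\tau,\\
&\partial_t b=\curl(u\times b),\qquad \dive u=\dive b=0.
\end{aligned}
\end{equation}
A pair $(u,b)$ is a \emph{frozen-in solution} if there are subsolutions $(u_n,b_n,\tau_n)$ with $(u_n,b_n)\to(u,b)$ in $C(I;L^2)$ and $\tau_n\to0$ in $C(I;L^1)$.
\end{defin}

Frozen-in solutions are weak solutions of ideal MHD. For them, the obvious necessary condition for being an ideal limit is also sufficient.

\begin{thm}\label{thm:strong}
A frozen-in solution is an ideal limit of smooth solutions of \eqref{MHD1}--\eqref{MHD3} if and only if its energy is non-increasing.
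\end{thm}

When the limit carries no magnetic field, we obtain a complete characterisation.

\begin{cor}\label{cor:euler}
A pair $(u,0)$ is an ideal limit of smooth solutions of \eqref{MHD1}--\eqref{MHD3} if and only if $u\in C(I;L^2)$ is a weak solution of the Euler equations and $\|u(t)\|_{L^2}$ is non-increasing.
\end{cor}

In particular, the solutions of \cite{BDSV} with decreasing energy and H\"older exponent arbitrarily close to $1/3$ are ideal limits. Since one initial datum may have infinitely many solutions with constant energy \cite{DLS}, the property of being an ideal limit does not select a unique solution.

Theorem \ref{thm:strong} also applies to the solutions of \cite[Theorem 1.1]{EPP}. They have strictly decreasing energy, and they are constructed as uniform limits of subsolutions supported in a fixed ball, with stresses tending to zero uniformly. Rescaling them to fit in the torus, we get the following consequence.

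\begin{cor}\label{cor:EPP}
There are H\"older continuous ideal limits of smooth solutions of \eqref{MHD1}--\eqref{MHD3} whose energy is strictly decreasing, whose cross helicity is not constant, and whose magnetic helicity is a non-zero constant.
\end{cor}

\vspace{0.3cm}
Theorem \ref{thm:strong} is deduced from our main theorem. It says that every positive semidefinite stress allowed by the energy inequality is the Maxwell stress of a small-scale magnetic field which evolves freely from its initial value.

\begin{thm}\label{thm:main}
Let $(u,b,\tau)$ be a subsolution such that $\tau\ge0$ and
\[
t\mapsto\int_{\T^3}\big(|u|^2+|b|^2+\tr\tau\big)\,dx\quad\text{is non-increasing.}
\]
Then for every $\nu>0$ there are a smooth initial datum and a number $\mu_\nu>0$ with the following properties. For $0\le\mu\le\mu_\nu$ the solution $(u^{\nu,\mu},b^{\nu,\mu})$ of \eqref{MHD1}--\eqref{MHD3} with this datum is smooth on $\T^3\times I$, and
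\begin{equation}\label{conv}
\|u^{\nu,\mu}-u\|_{L^2}+\|b^{\nu,\mu}-b\|_{H^{-1}}+\|b^{\nu,\mu}\otimes b^{\nu,\mu}-b\otimes b-\tau\|_{H^{-2}}\to0
\end{equation}
as $\nu\to0$, uniformly in $t\in I$ and $\mu\in[0,\mu_\nu]$.
\end{thm}

In \cite{FL} weak ideal limits are not assumed to solve ideal MHD. The second half of the next corollary shows that they may violate the momentum equation by an arbitrary smooth force of mean zero. The first half applies to the solutions of \cite{GS}.

\begin{cor}\label{cor:weak}
Every frozen-in solution is a weak ideal limit of smooth solutions of \eqref{MHD1}--\eqref{MHD3}. So is every smooth pair of divergence-free fields for which $\partial_tb=\curl(u\times b)$ and $\int u\,dx$ is constant.
\end{cor}

The results have three limitations. The number $\mu_\nu$ is much smaller than $\nu$, and we do not estimate it. The initial data depend on $\nu$, although in Theorem \ref{thm:strong} they converge strongly; for fixed data, selection can occur \cite{BTW}. Finally, the construction makes no use of reconnection, and we do not know whether the frozen-in assumption in Theorem \ref{thm:strong} can be replaced by the conservation of magnetic helicity.

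\vspace{0.3cm}
The proof draws on several known ideas. A tangled magnetic field behaves like a viscoelastic material \cite{OP,HSB}. In such materials oscillations persist \cite{KLST}, and their homogenization produces memory \cite{SP}. We use the Mikado flows of \cite{DS}, concentrated as in \cite{MS}, and lamination hulls as in \cite{MSv}. Laminates of a stiff and a very soft phase were used to realise prescribed elasticity tensors by Milton and Cherkaev \cite{MC}. The strategy is explained in \S\ref{sec:overview} and carried out in \S\S\ref{sec:transport}--\ref{sec:realisation}. A stability estimate is proved in the Appendix.

\section{Background}

In this section we fix the notation and record two elementary lemmas.

\subsection{Lagrangian notation}
We write $(\nabla u)_{ij}=\partial_ju_i$, $(\dive\tau)_i=\partial_j\tau_{ij}$ and $(a\otimes n)v=(n\cdot v)a$. Symmetric matrices are ordered as quadratic forms, and $\mathring\tau$ is the traceless part of $\tau$. The notation $v\parallel n$ means that $v$ is a multiple of $n$, possibly zero.

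A \emph{motion} is a smooth family $\phi(\cdot,t)$, $t\in I$, of diffeomorphisms of $\T^3$ such that $F=\nabla\phi$ has determinant one. Its velocity is defined by $\partial_t\phi=u\circ\phi$, and $D_t=\partial_t+u\cdot\nabla$. To a subsolution we attach the motion that starts from the identity. We identify functions of the position $x=\phi(X,t)$ with functions of the \emph{label} $X$. Then $\dive_x(Fv)=\dive_Xv$, and the induction equation in \eqref{sub} says that $b=FB$ for a divergence-free field $B(X)$. Since the rows of $F$ are curl-free,
\begin{equation}\label{meanzero}
\int_{\T^3}F\curl_XV\,dX=0\qquad\text{for every smooth }V.
\end{equation}

The upper convected derivative is $\cL_u\tau=D_t\tau-\nabla u\,\tau-\tau\,\nabla u^T$. It satisfies $\cL_u(FCF^T)=F\,\partial_tC\,F^T$ for $C=C(X,t)$. For a subsolution,
\begin{equation}\label{energy}
\frac{d}{dt}\int_{\T^3}\big(|u|^2+|b|^2+\tr\tau\big)\,dx=\int_{\T^3}\tr\cL_u\tau\,dx.
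\end{equation}
Any function times $\Id$ may be added to the stress of a subsolution, since this only changes the pressure. We will often add $\rho(X)e^{-\Lambda t}\Id$ with $\rho\ge0$, for which
\begin{equation}\label{pressure}
\cL_u(\rho e^{-\Lambda t}\Id)\le-(\Lambda-2|\nabla u|)\rho e^{-\Lambda t}\Id.
\end{equation}

\subsection{Oscillations and positive matrices}
Fix a motion. A \emph{profile} is a smooth function $f(X,Y,t,\epsilon)$ on $\T^3\times\T^3\times I\times[0,1]$, evaluated at $Y=\lambda X$ and $\epsilon=1/\lambda$, where $\lambda\in\N$ is large. We denote by $\langle f\rangle$ its mean in $Y$ at $\epsilon=0$. The operators $D_t$ and $\lambda^{-1}\nabla$ map profiles to profiles, and $f\to\langle f\rangle$ in $C(I;H^{-1})$ as $\lambda\to\infty$. The next lemma is a version of the stationary phase argument of \cite{DLS2}.

\begin{lem}\label{lem:antidiv}
Let $f$ be a vector-valued profile with $\langle f\rangle=0$, and suppose that $\int f\,dx=0$ for all $t$ and $\lambda$. Then $f=\dive S$ for a smooth symmetric $S$ with $|S|+|D_tS|+\lambda^{-1}|\nabla S|=O(\lambda^{-1})$.
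\end{lem}

\begin{proof}
The symmetric matrix $r(\xi)v=(v\otimes\xi+\xi\otimes v-(v\cdot\xi)\Id)/(i|\xi|^2)$ maps $i\xi$ to $v$. Apply $r(2\pi F^{-T}k)$ to the $k$th Fourier coefficient in $Y$ of $f|_{\epsilon=0}$. This gives a symmetric profile $S_1$ such that $f-\dive(\lambda^{-1}S_1)=\lambda^{-1}f_1$ for a profile $f_1$. Repeating the procedure with $f_1-\langle f_1\rangle$, we get
\[
f-\dive(\lambda^{-1}S_1+\lambda^{-2}S_2)=\lambda^{-1}\langle f_1\rangle+\lambda^{-2}f_2.
\]
The right-hand side has mean zero and is $O(\lambda^{-1})$ in $C^1(\T^3\times I)$. We apply to it the Fourier multiplier in $x$ with symbol $r$, whose kernel is integrable.
\end{proof}

The following decomposition goes back to Nash \cite{Nash}.

\begin{lem}\label{lem:nash}
If $C(X,t)$ is smooth and positive definite on $\T^3\times I$, then $C=\sum_ic_i\,a_i\otimes a_i$ with finitely many smooth functions $c_i>0$ and primitive vectors $a_i\in\Z^3$, among which are $e_1,e_2,e_3$.
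\end{lem}

\begin{proof}
Rational directions are dense and the range of $C$ is compact. Hence the range lies in the interior of the convex cone generated by finitely many matrices $a_i\otimes a_i$. Near each interior point the coefficients can be chosen positive and affine, and we patch these choices with a partition of unity.
\end{proof}

\section{An overview of the proof}\label{sec:overview}

Convergence of subsolutions will mean convergence of $(u,b)$ in $C(I;L^2)$ and of $\tau$ in $C(I;H^{-2})$. Recall that $L^1(\T^3)$ embeds in $H^{-2}(\T^3)$.

\begin{defin}
A stress $\tau$ is \emph{passive} if $\tau>0$ and $\cL_u\tau<0$ everywhere. A subsolution is passive if its stress is.
\end{defin}

Thus $\tau=FCF^T$ is passive when $C$ is positive and strictly decreasing in time. This is the stress of a collection of Hookean springs which are attached to the fluid and are cut according to a schedule fixed in advance. By \eqref{energy}, the assumption of Theorem \ref{thm:main} is the far weaker inequality $\int\tr\cL_u\tau\le0$. We first remove the integral, then the trace, and finally the springs.

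\begin{prop}\label{prop:A}
A subsolution with $\tau>0$ and $\int\tr\cL_u\tau\,dx<0$ on $I$ is a limit of subsolutions satisfying
\begin{equation}\label{local}
\tau>0\ \text{ and }\ \tr\cL_u\tau<0\ \text{ everywhere},\qquad \cL_u\tau<0\ \text{ on }\supp b.
\end{equation}
\end{prop}

\begin{prop}\label{prop:B}
A subsolution satisfying \eqref{local} is a limit of passive subsolutions.
\end{prop}

\begin{prop}\label{prop:C}
The conclusion of Theorem \ref{thm:main} holds for passive subsolutions.
\end{prop}

For Proposition \ref{prop:A} we move the stress into a thin network which carries no magnetic field, and we send energy through the network by travelling waves.

For Proposition \ref{prop:B} the springs have to be turned without loss of energy. We let the fluid slip along planes on which the shear stress almost vanishes. After a slip we fold the lubricating layers, so that they transmit shear again. A slip of size $h$ costs $O(h^2)$, and three slips make an infinitesimal rotation. Hence rotations cost nothing in the limit.

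Viscosity enters only in Proposition \ref{prop:C}. A spring is replaced by a fine zigzag, which cannot straighten as long as it lies in a strongly sheared layer. The shear unwinds exponentially, and so its initial size determines the time at which the spring is cut. In this way the whole schedule is written into the initial data.

\section{Transport of energy}\label{sec:transport}

This section contains the proof of Proposition \ref{prop:A}.

\subsection{A network without magnetic field}

\begin{lem}\label{lem:network}
A subsolution $(u,b,\tau)$ as in Proposition \ref{prop:A} is a limit of subsolutions $(u,FB',\tau_0+\sigma)$ with the following properties. The stress $\tau_0$ is passive, $\sigma\ge0$, and $\int\tr\cL_u\sigma\,dx<0$ on $I$. There is a connected open set $U$ of labels such that $B'=0$ in $U$ and $\sigma$ is compactly supported in $U\times I$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:nash}, $\tau=\sum_{i=1}^Nc_i\,Fa_i\otimes Fa_i$. Let $\Gamma_i\subset\T^3$ be the closed geodesic through the origin with direction $a_i$, and let $\Gamma=\bigcup_i\Gamma_i$. The set $\{X\colon\lambda X\in\Gamma\}$ is connected, because each of its lines meets $\lambda^{-1}\Z^3$ and these points are joined by coordinate lines.

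Let $r>0$ be small and put $r_i=10^{-i}r$. Fix a smooth function $0\le h\le1$ with $h=0$ on $[0,1]$ and $h=1$ on $[2,\infty)$. Define $\Pi_i\colon\T^3\to\T^3$ by $\Pi_i(z,y)=(z,h(|y|/r_i)y)$ in axial and transversal coordinates around $\Gamma_i$, and by the identity elsewhere. This map has a universally bounded Lipschitz constant and moves points by at most $2r_i$. It has rank one in the $r_i$-neighbourhood of $\Gamma_i$.

We view $B$ as a closed two-form and pull it back successively, for $i=1,\dots,N$, by the maps $X\mapsto X+\lambda^{-1}(\Pi_i-\mathrm{id})(\lambda X)$. The result is a divergence-free field $B'$ which is bounded independently of $r$ and $\lambda$. It equals $B$ where $\dist(\lambda X,\Gamma)\ge r$. It vanishes where $\dist(\lambda X,\Gamma_i)<r_i/2$, since the maps $\Pi_j$ with $j>i$ move points by less than $r_i/2$ in total. We set $U=\{X\colon\dist(\lambda X,\Gamma)<r_N/2\}$.

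Choose smooth functions $\psi_i\ge0$ on $\T^3$ with mean one and $a_i\cdot\nabla\psi_i=0$, supported within distance $r_N/4$ of $\Gamma_i$. Put
\[
\sigma=\sum_i\psi_i(\lambda X)\,c_i\,Fa_i\otimes Fa_i.
\]
Then $\langle\sigma\rangle=\tau$ and $\langle\cL_u\sigma\rangle=\cL_u\tau$, so that $\int\tr\cL_u\sigma<0$ for large $\lambda$. The divergence does not act on the factors $\psi_i(\lambda X)$. Lemma \ref{lem:antidiv} therefore gives $\dive(\tau-\sigma)=\dive S$ with $|S|+|\cL_uS|=O(\lambda^{-1})$. Fix $\Lambda>2\|\nabla u\|_\infty$ and let
\[
\tau_0=S+F(B\otimes B-B'\otimes B')F^T+\rho(X)e^{-\Lambda t}\Id.
\]
Here $\rho\ge r$ is equal to a large constant, independent of $r$ and $\lambda$, where $\dist(\lambda X,\Gamma)\le r$, and $\int\rho=O(r)$. The middle term is annihilated by $\cL_u$. By \eqref{pressure}, $\tau_0$ is passive for large $\lambda$. We conclude by taking first $r$ small and then $\lambda$ large.
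\end{proof}

\subsection{Travelling waves}
A shear wave with amplitude $\alpha$ and speed $v$ relative to the fluid carries the energy flux $v\alpha^2/2$. The next lemma makes this precise.

\begin{lem}\label{lem:wave}
Let $(u,b,\tau)$ be a subsolution and $j\in\{1,2,3\}$. Let $c$ be a constant such that $v=c-u_j$ has no zeros, and let $\alpha$ be smooth with $\supp\alpha\cap\supp b=\emptyset$. Then for $\lambda\in2\pi\N$ there are subsolutions $(u+w,b,\tau')$, equal to $(u,b,\tau)$ outside $\supp\alpha$, such that uniformly as $\lambda\to\infty$,
\begin{gather*}
|w|\le|\alpha|+o(1),\qquad
|\tau'-\tau|\lesssim|v\alpha|+\alpha^2+|\mathring\tau|\,|\alpha/v|+o(1),\\
\tr\cL_{u+w}\tau'=\tr\cL_u\tau+\partial_j(v\alpha^2)+o(1).
\end{gather*}
The implicit constant is universal.
\end{lem}

\begin{proof}
We may assume that $j=1$. Let $\theta=\lambda(x_1-ct)$, and let a bar denote the mean in $\theta$. Put
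\[
Z=\lambda^{-3}\curl(\alpha\sin\theta\,e_3),\qquad w=\Delta Z=\alpha\cos\theta\,e_2+O(\lambda^{-1}).
\]
Since $w\times b=0$, the induction equation is unaffected. Since $w=\dive(\nabla Z+\nabla Z^T)$, the momentum equation holds for $u+w$ with the stress $\tau+S$, where
\[
S=S_0+w\otimes w,\qquad S_0=\partial_t(\nabla Z+\nabla Z^T)+u\otimes w+w\otimes u+N
\]
and $N$ is any divergence-free symmetric field. We take
\[
N_{ij}=\lambda^{-2}\varepsilon_{ikl}\varepsilon_{jmn}\partial_k\partial_m(\alpha\cos\theta\,N'_{ln})
\]
with $N'(x,t)$ symmetric. Its leading term is $\alpha\cos\theta$ times a symmetric matrix that annihilates $e_1$ and is otherwise at our disposal. We can thus arrange that
\[
S_0=-\alpha\cos\theta\Big(v\,(e_1\otimes e_2+e_2\otimes e_1)+\frac{\tau_{12}}{v}\,e_2\otimes e_2\Big)+O(\lambda^{-1}).
\]
Both $w$ and $S_0$ are linear combinations of $\cos\theta$ and $\sin\theta$.

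Given a function $f$, we add to $\tau+S$ a multiple of $\Id$ so that the sum $\tau'$ satisfies $\tr\tau'=\tr\tau-|w|^2+2f$. Let $D_t'=D_t+w\cdot\nabla$. Multiplying the equation $D_t'w+w\cdot\nabla u=\dive S$ by $w$ gives
\[
\tfrac12D_t'|w|^2+S:\nabla w=\dive(Sw)-(w\otimes w):\nabla u.
\]
It follows that $\frac12\tr\cL_{u+w}\tau'=\frac12\tr\cL_u\tau+D_t'f-G$, where
\[
G=\tau:\nabla w+S_0:\nabla u+\dive(Sw)-\tfrac12w\cdot\nabla\tr\tau.
\]
We have $G=\lambda\partial_\theta(\tau_{12}\alpha\cos\theta-v\alpha^2\cos^2\theta)+O(1)$ and $D_t'\theta=-\lambda v+O(1)$. Hence the terms of order $\lambda$ cancel in $D_t'f_0-G$ if
\[
f_0=-\frac{\tau_{12}\alpha}{v}\cos\theta+\frac{\alpha^2}{2}\cos2\theta.
\]
Write $D_t'f_0-G=R(x,t,\theta)+O(\lambda^{-1})$. Since $D_t'f_0=\partial_tf_0+\dive((u+w)f_0)$ and $\overline{f_0}=0$,
\[
\overline R=\lim_{\lambda\to\infty}\dive\big(\overline{wf_0}-\overline{Sw}\big)=\tfrac12\partial_1(v\alpha^2).
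\]
The lemma follows with $f=f_0+\lambda^{-1}f_1$, where $v\,\partial_\theta f_1=R-\overline R$ and $\overline{f_1}=0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:A}}
We start from a subsolution given by Lemma \ref{lem:network} and put $g=\tr\cL_u\sigma$. Fix $0\le\zeta_0\in C_c^\infty(U)$ with integral one. Since $U$ is connected, Bogovski\u{\i}'s formula \cite[\S III.3]{Gal}, applied along a finite chain of balls, gives a smooth $Q^0(X,t)$ with compact support in $U\times I$ and $\dive_XQ^0=-g+\zeta_0\int g$.

The cost of a wave is sublinear in its flux, and so we concentrate the flux. For small $\delta>0$ choose smooth functions $0\le\psi_j\le2/\delta$ on $\T^3$ with mean one, $\partial_j\psi_j=0$ and $|\supp\psi_j|\le\delta$. Write $(\psi_j-1)e_j=\curl V_j$ and set
\[
Q=Q^0+\lambda^{-1}\curl_X\sum_jQ^0_jV_j(\lambda X)=\sum_jQ_j^0\psi_j(\lambda X)e_j+O(\lambda^{-1}).
\]
The field $q=FQ$ satisfies $g+\dive q\le0$. Fix $\lambda$ so large that the last error term is at most $\delta$. Then there is $0\le\zeta\in C_c^\infty(U)$, positive on the support of $q$, such that
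\[
|q|\le\zeta^2,\qquad \zeta\lesssim\delta^{-1/2},\qquad\int\zeta\lesssim\delta^{1/2}.
\]
The implicit constants here and below are independent of $\delta$. The functions $\gamma_{j\pm}=\frac12(\zeta\pm q_j/\zeta)$ are smooth, $|\gamma_{j\pm}|\le\zeta$, and $q_j=\gamma_{j+}^2-\gamma_{j-}^2$.

Let $c=\delta^{-1/2}$. We first add $Mc^{1/2}\zeta\,\Id$ to the stress, where $M$ is a large constant. This changes neither $\mathring\tau$ nor $\tr\cL_u\tau$. From now on $\zeta$ and $\gamma_{j\pm}$ are kept fixed as functions of $(x,t)$. We apply Lemma \ref{lem:wave} six times, with $v=\pm c-u_j$ and $\alpha=\gamma_{j\pm}|v|^{-1/2}$, where $u$ is the current velocity.

As long as $|u|\le c/2$ and $|\mathring\tau|\le c^2$, each application changes the velocity by $O(c^{-1/2}\zeta)$ and the stress by $O(c^{1/2}\zeta)$, up to arbitrarily small errors. Since $\zeta\lesssim c$, these two conditions hold throughout if $\delta$ is small. If $M$ is large, independently of $\delta$, the final stress is positive definite. The final value of $\tr\cL_u\tau$ is as close as we wish to
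\[
\tr\cL_u\tau_0+g+\dive q<0.
\]
Near the support of the magnetic field nothing has changed, and there the stress is $\tau_0$. Thus \eqref{local} holds.

At each time, the change of the velocity has squared $L^2$ norm $\lesssim c^{-1}\int\zeta^2\lesssim\delta^{1/2}$, and the change of the stress has $L^1$ norm $\lesssim c^{1/2}\int\zeta\lesssim\delta^{1/4}$. We let $\delta\to0$. \qed

\section{Laminates of stress histories}\label{sec:laminates}

We now prove Proposition \ref{prop:B}. In \S\ref{sec:hull} it is reduced to a statement about functions of time only, which is then proved in \S\S\ref{sec:slip}--\ref{sec:rotations}.

\subsection{The lamination hull}\label{sec:hull}
A \emph{history} is a pair $H=(A,\tau)$ of smooth matrix-valued functions on $I$, with $A$ traceless and $\tau$ symmetric. We give the space of histories the norm $\|A\|_{C^0}+\|\tau\|_{C^1}$. A history is \emph{passive} if
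\[
\tau>0\quad\text{and}\quad\cL_A\tau:=\dot\tau-A\tau-\tau A^T<0\quad\text{on }I.
\]
We denote by $F$ the solution of $\dot F=AF$, $F(0)=\Id$. A \emph{normal} of $A$ is a non-zero solution of $\dot n=-A^Tn$, that is, a function $F^{-T}k$ with $k\ne0$. A subsolution assigns to each label $X$ the history $H_X$ of $(\nabla u,\tau)$ along its trajectory.

\begin{defin}
Histories $(A_1,\tau_1)$ and $(A_2,\tau_2)$ are \emph{compatible} if there are a normal $n$ of $A_1$ and a smooth $a(t)\perp n(t)$ such that
\[
A_2-A_1=a\otimes n\qquad\text{and}\qquad(\tau_2-\tau_1)n\parallel n\qquad\text{on }I.
\]
Let $\cP_0^\Lambda$ be the set of passive histories with $2\|A\|_{C^0}<\Lambda$. Let $\cP_{m+1}^\Lambda$ consist of the convex combinations of two compatible elements of $\cP_m^\Lambda$, and let $\cP=\bigcup_{m,\Lambda}\cP_m^\Lambda$. The \emph{cost} of a history is
\[
\Phi(A,\tau)=\inf\big\{\|\rho\|_{C^0}\colon\rho\in C^\infty(I),\ (A,\tau+\rho\,\Id)\in\cP\big\}.
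\]
\end{defin}

Note that $n$ is a normal of $A_1+\sigma a\otimes n$ for every $\sigma\in\R$. Therefore the compatible pairs whose segment contains $H$ in its interior are the pairs $H^{\sigma_-},H^{\sigma_+}$ with $\sigma_-<0<\sigma_+$ and
\begin{equation}\label{line}
H^\sigma=H+\sigma\big(Fd\otimes F^{-T}k,\ F\Sigma F^T+q\,\Id\big),\qquad d(t)\cdot k=0,\quad\Sigma(t)k=0.
\end{equation}
Here $k\ne0$ is constant, $\Sigma(t)$ is symmetric and $q(t)$ is scalar. For fixed $(k,d,\Sigma,q,\sigma)$ the map $H\mapsto H^\sigma$ is continuous. By induction, the sets $\cP_m^\Lambda$ are open. They increase with $m$ and $\Lambda$. By \eqref{pressure}, they are preserved when $\rho e^{-\Lambda t}\Id$ is added to $\tau$ for a constant $\rho\ge0$.

\begin{lem}\label{lem:insert}
Suppose a subsolution satisfies $\Phi(H_X)=0$ for all $X$, and that $H_X$ is passive for $X\in\supp B$. Then it is a limit of passive subsolutions.
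\end{lem}

\begin{proof}
We begin with a remark. Suppose that the histories of a subsolution belong to $\cP_m^\Lambda$ outside a closed set $E$ of measure less than $\delta$, and that $2\|\nabla u\|_\infty<\Lambda$. Add $\rho(X)e^{-\Lambda t}\Id$ to the stress, where $\rho\ge0$ is a large constant on $E$ and $\int\rho\lesssim\delta$. Then all the histories belong to $\cP_m^\Lambda$, and passive ones remain passive. The constant depends only on $\Lambda$, a bound for the histories and a lower bound for $\Lambda-2\|\nabla u\|_\infty$. We call this operation a \emph{repair}.

The labels with non-passive history form a compact set disjoint from $\supp B$. Given $\epsilon>0$, we cover it by finitely many balls $U_j$, disjoint from $\supp B$, such that $H_X+(0,\rho_j\Id)\in\cP_m^\Lambda$ for $X\in U_j$ and some $\rho_j(t)$ with $|\rho_j|<\epsilon$. We may take the same $m$ and $\Lambda>2\|\nabla u\|_\infty$ for all $j$. Choose $\chi_j\in C_c^\infty(U_j;[0,1])$ with disjoint supports such that $\sum_j\chi_j=1$ in $\bigcup_jU_j$ outside a closed set of arbitrarily small measure. We add $\sum_j\chi_j\rho_j\Id$ to the stress and make a repair. We may therefore assume that $H_X\in\cP_m^\Lambda$ for all $X$.

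It remains to lower $m$ by one. The labels with $H_X\notin\cP_{m-1}^\Lambda$ form a compact set disjoint from $\supp B$. We cover it by balls $U_j$ as before, now in such a way that one choice of $(k_j,d_j,\Sigma_j,q_j,\sigma_{j\pm})$ in \eqref{line} gives $H_X^{\sigma_{j\pm}}\in\cP_{m-1}^\Lambda$ for all $X\in\overline{U_j}$. After slightly rotating $(k_j,d_j,\Sigma_j)$ and rescaling $k_j$ and $d_j$, we have $k_j\in\Z^3$. Choose $\chi_j$ as before. Choose also smooth $1$-periodic functions $h_j$ such that $h_j''$ takes values in $[\sigma_{j-},\sigma_{j+}]$ and equals one of the endpoints outside a closed set of arbitrarily small measure. With $h_j$ evaluated at $\lambda k_j\cdot X$, put
\begin{align*}
v&=\lambda^{-2}\curl_X\sum_j\chi_jh_j\frac{d_j\times k_j}{|k_j|^2}=\lambda^{-1}\sum_j\chi_jh_j'd_j+O(\lambda^{-2}),\\
u'&=u+w,\quad w=Fv,\qquad
\tau'=\tau+\sum_j\chi_jh_j''\big(F\Sigma_jF^T+q_j\Id\big)+S.
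\end{align*}
Since $w\times b=0$, the triple $(u',b,\tau')$ is a subsolution provided that
\[
\dive S=D_tw+w\cdot\nabla u'-\dive\sum_j\chi_jh_j''F\Sigma_jF^T.
\]
Because $\Sigma_jk_j=0$, the right-hand side is a profile with zero mean in $Y$. Its integral vanishes by \eqref{meanzero}. We take $S$ from Lemma \ref{lem:antidiv}. Then $(u',b,\tau')\to(u,b,\tau)$ as $\lambda\to\infty$.

Along a trajectory of $u'$ the old label $X$ moves with velocity $v$. In $\supp\chi_j$ both $X$ and $\lambda k_j\cdot X$ therefore change at the rate $O(\lambda^{-1})$. Consequently the new history of a label $X\in\supp\chi_j$ is
\[
H_X^{\sigma}+O(\lambda^{-1}),\qquad\sigma=\chi_j(X)h_j''(\lambda k_j\cdot X),
\]
and for all other labels it is $H_X+O(\lambda^{-1})$. Outside a closed set of small measure, the main terms lie in a compact subset of the open set $\cP_{m-1}^\Lambda$. For all labels they lie in a compact subset of $\{2\|A\|_{C^0}<\Lambda\}$ that does not depend on $\chi_j$ and $h_j$. For large $\lambda$, a repair of arbitrarily small size thus puts all the histories in $\cP_{m-1}^\Lambda$, and those on $\supp B$ are still passive.
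\end{proof}

For an interval $J$ we write $\|f\|_J=\sup_{J\cap I}|f|+\int_{J\cap I}|\dot f|$. Until the end of \S\ref{sec:slip}, implicit constants depend only on an upper bound for $\int_I|A|$. In particular, $\|F\|_I+\|F^{-1}\|_I\lesssim1$.

\begin{lem}\label{lem:cost}
The cost $\Phi$ is upper semicontinuous, convex on segments with compatible endpoints, and positively homogeneous in $\tau$. It vanishes if $\tau\ge0$ and $\cL_A\tau\le0$. In general,
\begin{equation}\label{crude}
\Phi(A,\tau)\lesssim\|\tau\|_I.
\end{equation}
\end{lem}

\begin{proof}
The set $\cP$ is open and invariant under positive scaling of $\tau$. Adding multiples of $\Id$ to two stresses does not affect their compatibility. This proves the first sentence. For the second, add $\epsilon e^{-\Lambda t}\Id$. For \eqref{crude}, choose smooth $\alpha>2|A|$ and $\gamma>|\cL_A\tau|$, and solve $-\dot\rho=\alpha\rho+\gamma$ with $\rho(T)>\|\tau\|_{C^0}$. Then $(A,\tau+\rho\Id)$ is passive. Gronwall's inequality gives the bound when the three choices approach equality.
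\end{proof}

\subsection{The cost of a slip}\label{sec:slip}
For $n\ne0$ we write $\hat n=n/|n|$ and denote the shear traction by $\sh_n\tau=\tau\hat n-(\hat n\cdot\tau\hat n)\hat n$. The next lemma improves on \eqref{crude} in the presence of a large shear.

\begin{lem}\label{lem:lubricate}
Let $n$ be a normal of $A$, and let $a\perp n$ be smooth with $\supp a\subset(t_0,\infty)$, where $t_0<T$. Then
\[
\Phi(A+a\otimes n,\tau)\lesssim\|\tau\|_I+\|a\otimes n\|_{L^1}\|\sh_n\tau\|_{[t_0,T]}.
\]
\end{lem}

\begin{proof}
We construct $\tau_*$ such that $(A+2a\otimes n,\tau_*)$ is passive and $\sh_n\tau_*=\sh_n\tau$. This history is compatible with $(A,2\tau-\tau_*)$, and their midpoint is $(A+a\otimes n,\tau)$. By Lemma \ref{lem:cost} it then suffices to estimate $\|\tau_*\|_I$.

After rescaling $a$ and $n$ and rotating the coordinates, $n=F^{-T}e_3$. Define
\[
s=2\int_0^tF^{-1}a,\qquad g=|n|F^{-1}\sh_n\tau,\qquad r=\frac{F^{-1}n}{|n|^2}-e_3-s.
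\]
These vectors are orthogonal to $e_3$, and we regard them as elements of $\R^2$. With $G=\Id+s\otimes e_3$, the fundamental matrix of $A+2a\otimes n$ is $FG$. We set
\[
\tau_*=FG\,P\,G^TF^T,\qquad P=\begin{pmatrix}\beta\,\Id_2&g+\kappa r\\(g+\kappa r)^T&\kappa\end{pmatrix}
\]
with scalar functions $\beta$ and $\kappa$. Then $\tau_*n=Fg+\kappa n/|n|^2$, so the shear traction is the required one. Passivity means that $\dot P<0$ and $P(T)>0$.

Choose a smooth non-decreasing $w$ that equals a constant $w_0\lesssim1$ for $t\le t_0$ and equals $w_0(1+\|a\otimes n\|_{L^1})$ from the first point of $\supp a$ onwards. For suitable $w_0$ and a suitable smooth $\varrho\ge|\dot r|+|\dot s|$ we have
\[
w\ge1+|r|+|s|,\qquad\int_I\varrho/w\lesssim1.
\]
Take a smooth $\gamma>|\dot g|$ and a number $\gamma_T>|g(T)|$, and solve
\[
-w\dot\kappa=\gamma+\varrho\kappa,\quad (w\kappa)(T)=\gamma_T,\qquad\dot\beta=5w^2\dot\kappa,\quad\beta(T)=5(w^2\kappa)(T).
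\]
Then $|\frac{d}{dt}(g+\kappa r)|\le2w|\dot\kappa|$ on $I$, and $|g+\kappa r|\le2w\kappa$ at $t=T$. Since $4<5$, this gives $\dot P<0$ and $P(T)>0$.

Let $E=\int_Iw\gamma+w(T)\gamma_T$. As $w$ is non-decreasing, we have $w|g|\le E$ and, by Gronwall's inequality, $w^2\kappa\lesssim E$. Hence $\int w^2|\dot\kappa|=\int(w\gamma+w\varrho\kappa)\lesssim E$, and so $\|\beta\|_I\lesssim E$. Apart from $\beta$, the entries of $GPG^T$ are sums of terms of two kinds: a component of $g$ times at most one component of $s$, or $\kappa$ times at most two components of $(r,s)$. The preceding bounds and $\int\varrho/w\lesssim1$ show that each such term has norm $\|\cdot\|_I\lesssim E$. Thus $\|\tau_*\|_I\lesssim E$. Finally, $E$ can be taken arbitrarily close to
\[
\int_Iw|\dot g|+w(T)|g(T)|\lesssim\|\tau\|_I+\|a\otimes n\|_{L^1}\|\sh_n\tau\|_{[t_0,T]}.\qedhere
\]
\end{proof}

Lemma \ref{lem:lubricate} charges for the shear traction at all times after the slip. To avoid this we will fold the slip planes into four orientations $m_{j\pm}=e_3\pm e_j$, $j=1,2$. The following algebraic lemma says that the folded structure transmits an arbitrary traction, although none of its planes carries shear.

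\begin{lem}\label{lem:algebra}
Let $l$ be a vector not parallel to $e_3$, and let $K$ be positive definite with $l\cdot Ke_3\ne0$. For every $g\in\R^3$ there are symmetric matrices $\Sigma_{j\pm}$, $j=1,2$, depending linearly on $g$ and smoothly on $K$, such that with $\Sigma_j=\frac12(\Sigma_{j+}+\Sigma_{j-})$,
\begin{gather}
(\Sigma_{j+}-\Sigma_{j-})e_j=0,\qquad(\Sigma_1-\Sigma_2)l=0,\qquad\tfrac12(\Sigma_1+\Sigma_2)e_3=g,\label{alg1}\\
\Sigma_{j\pm}m_{j\pm}\parallel Km_{j\pm}.\label{alg2}
\end{gather}
\end{lem}

\begin{proof}
The quadruples satisfying \eqref{alg2} form a $16$-dimensional space that depends smoothly on $K$. It suffices to show that the left-hand sides of \eqref{alg1} map this space onto $\R^{12}$, since the solution of least norm then has the stated dependence.

We identify vectors with linear forms and symmetric matrices with quadratic forms, so that a symmetrised tensor product becomes a product of polynomials. A functional annihilating the range is given by vectors $\alpha_1,\alpha_2,\beta,\gamma$ such that
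\[
Q_{j\pm}:=\gamma e_3-(-1)^j\beta l\pm\alpha_je_j=\xi_{j\pm}m_{j\pm}\quad\text{for some }\xi_{j\pm}\perp Km_{j\pm}.
\]
Reducing modulo $e_j$, we see that $\xi_{j\pm}=\xi_j\pm\mu_je_j$ for a vector $\xi_j$ and a number $\mu_j$. Hence $Q_j:=\frac12(Q_{j+}+Q_{j-})=\xi_je_3+\mu_je_j^2$. Reducing $Q_1+Q_2=2\gamma e_3$ modulo $e_3$ gives $\mu_1=\mu_2=0$. Thus $\xi_j$ is orthogonal to $Ke_3$ and to $Ke_j$.

Next, $(\xi_1-\xi_2)e_3=Q_1-Q_2=2\beta l$, so that $\xi_1-\xi_2\parallel l$ by unique factorisation. Since $l\cdot Ke_3\neq0$, this forces $\xi_1=\xi_2$. This vector is orthogonal to $Ke_1$, $Ke_2$ and $Ke_3$, and so it is zero. Therefore all $Q_{j\pm}$ vanish, and so does the functional.
\end{proof}

\begin{lem}\label{lem:slip}
Let $n$ be a normal of $A$, and let $a\perp n$ be smooth with $\supp a\subset(t_0,t_2)$, where $t_0,t_2\in\R$. Then
\[
\Phi(A,\tau)-\Phi(A+a\otimes n,\tau)\lesssim\|a\otimes n\|_{L^1}\|\sh_n\tau\|_{[t_0,t_2]}.
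\]
\end{lem}

\begin{proof}
For $N>0$ the histories $(A+a\otimes n,\tau)$ and $(A-Na\otimes n,\tau)$ are compatible. Their convex combination with weights $N/(N+1)$ and $1/(N+1)$ is $(A,\tau)$. The lemma therefore follows, as $N\to\infty$, from the estimate
\begin{equation}\label{joint}
\Phi(A-Na\otimes n,\tau)\lesssim\|\tau\|_I+N\|a\otimes n\|_{L^1}\|\sh_n\tau\|_{[t_0,t_2]}.
\end{equation}

As before, let $n=F^{-T}e_3$ and $g=|n|F^{-1}\sh_n\tau$. Let $K=F^{-1}F^{-T}$ and $l=e_3+\epsilon e_1$, where $\epsilon\gtrsim1$ is so small that $l\cdot Ke_3\gtrsim1$ on $I$. Let $\Sigma_{j\pm}(t)$ be given by Lemma \ref{lem:algebra}. Choose $t_1<t_2$ with $\supp a\subset(t_0,t_1)$, and a smooth non-decreasing $\zeta$ with $\zeta=0$ for $t\le t_1$ and $\zeta=1$ for $t\ge t_2$. Define
\begin{align*}
\sigma_{j\pm}&=F\big[(1-\zeta)(g\otimes e_3+e_3\otimes g)+\zeta\Sigma_{j\pm}\big]F^T,\\
A_{j\pm}&=\mp\dot\zeta\,Fe_3\otimes F^{-T}e_j,\qquad A'=A-2Na\otimes n,
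\end{align*}
and put $\sigma_j=\frac12(\sigma_{j+}+\sigma_{j-})$ and $\sigma=\frac12(\sigma_1+\sigma_2)$. We split three times:
\begin{align*}
(A-Na\otimes n,\tau)&=\tfrac12(A,2\tau-\sigma)+\tfrac12(A',\sigma),\\
(A',\sigma)&=\tfrac12(A',\sigma_1)+\tfrac12(A',\sigma_2),\\
(A',\sigma_j)&=\tfrac12(A'+A_{j+},\sigma_{j+})+\tfrac12(A'+A_{j-},\sigma_{j-}).
\end{align*}
The first pair is compatible because $\sigma n=Fg$. In the other two splittings the two histories coincide for $t\le t_1$, while $A'=A$ for $t\ge t_1$. By \eqref{alg1} they are compatible with respect to the normals of $A'$ that equal $F^{-T}l$ and $F^{-T}e_j$, respectively, for $t\ge t_1$.

For every interval $J$ we have $\|\sigma_{j\pm}\|_J\lesssim\|\sh_n\tau\|_J$. Hence $\Phi(A,2\tau-\sigma)\lesssim\|\tau\|_I$ by \eqref{crude}. Moreover, $\int_I|A+A_{j\pm}|\lesssim1$, and
\[
n_{j\pm}=F^{-T}(e_3\pm\zeta e_j)
\]
is a normal of $A+A_{j\pm}$ which agrees with $n$ on $\supp a$. By \eqref{alg2}, $\sh_{n_{j\pm}}\sigma_{j\pm}=0$ for $t\ge t_2$. Lemma \ref{lem:lubricate}, applied to $A+A_{j\pm}$ and $-2Na\otimes n_{j\pm}$, now bounds $\Phi(A'+A_{j\pm},\sigma_{j\pm})$ by the right-hand side of \eqref{joint}. By convexity, \eqref{joint} follows.
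\end{proof}

\subsection{Rotations and the proof of Proposition \ref{prop:B}}\label{sec:rotations}

\begin{lem}\label{lem:rotate}
If $\omega(t)$ is smooth and antisymmetric, then $\Phi(A+\omega,\tau)=\Phi(A,\tau)$.
\end{lem}

\begin{proof}
Let $h=T/N$ and $t_j=jh$, $0\le j\le N$. Take a smooth partition of unity $\chi_j\ge0$ on $I$ with $\supp\chi_j\subset(t_j-h,t_j+h)$, and an orthonormal basis $n_{j1},n_{j2},n_{j3}$ of eigenvectors of $\tau(t_j)$. Starting from $A$, we run through the pairs $(j,i)$. At each step we add the term $\chi_j\,\omega\hat n\otimes\hat n$, where $n$ is the normal of the current matrix with $n(t_j)=n_{ji}$. Note that $\omega\hat n\perp n$.

All the intermediate matrices are bounded by $|A|+3|\omega|$. Hence, on $[t_j-h,t_j+h]$, we have $\hat n=n_{ji}+O(h)$, and $\sh_n\tau$ has a bounded derivative and vanishes at $t_j$. By Lemma \ref{lem:slip}, each of the $3(N+1)$ steps lowers the cost by at most $O(h^2)$. The final matrix $A_h$ therefore satisfies $\Phi(A,\tau)\le\Phi(A_h,\tau)+O(h)$.

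Since $\sum_in_{ji}\otimes n_{ji}=\Id$, we have $A_h\to A+\omega$ uniformly. Upper semicontinuity gives $\Phi(A,\tau)\le\Phi(A+\omega,\tau)$, and the converse follows by symmetry.
\end{proof}

\begin{lem}\label{lem:trace}
If $\tau>0$ and $\tr\cL_A\tau<0$ on $I$, then $\Phi(A,\tau)=0$.
\end{lem}

\begin{proof}
For a smooth unit vector $e(t)$ and a smooth $v(t)\perp e(t)$, the antisymmetric matrix $\omega=v\otimes e-e\otimes v$ satisfies $\omega e=v$. We draw two conclusions from this and Lemma \ref{lem:rotate}.

First, $\Phi(A,\cdot)$ is subadditive. Let $\Delta(t)$ be symmetric with polynomial entries. By Rellich's theorem \cite[\S II.6]{Kato}, it has a smooth unit eigenvector $e(t)$. If $\omega e=\dot e+A^Te-(e\cdot Ae)e$, then $\exp(-\int_0^te\cdot Ae)\,e$ is a normal of $A+\omega$. For any $\sigma$ the histories $(A+\omega,\sigma\pm\Delta)$ are thus compatible, and
\[
2\Phi(A,\sigma)\le\Phi(A,\sigma+\Delta)+\Phi(A,\sigma-\Delta).
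\]
By upper semicontinuity this holds for all smooth $\Delta$, and homogeneity gives subadditivity.

Secondly, for every smooth unit vector $e(t)$ and smooth $\beta(t)>0$,
\begin{equation}\label{string}
\dot\beta\le2(e\cdot Ae)\beta\quad\Longrightarrow\quad\Phi(A,\beta\,e\otimes e)=0.
\end{equation}
Indeed, if $\omega e=\dot e-Ae+(e\cdot Ae)e$, then $\cL_{A+\omega}(\beta\,e\otimes e)=(\dot\beta-2(e\cdot Ae)\beta)\,e\otimes e\le0$.

We now approximate $\tau$ by sums of such stresses. Put
\[
z(t,s)=(\tau/\tr\tau)^{1/2}\,(\sqrt2\cos2\pi s,\ \sqrt2\sin2\pi s,\ 1).
\]
Then $\int_0^1z\otimes z\,ds=\tau/\tr\tau$. Reparametrising $z/|z|$ by $\int_0^s|z|^2$, we obtain a smooth unit vector $e(t,s)$, $1$-periodic in $s$, with $\int_0^1e\otimes e\,ds=\tau/\tr\tau$. Hence there is a smooth $f(t,s)$, periodic in $s$, with $\partial_sf=2e\cdot Ae-2(A:\tau)/\tr\tau$. For $N\in\N$ let
\[
\tau_{N,s}(t)=\beta\,e\otimes e,\qquad\beta=\tr\tau\,\exp(f/N),
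\]
where $e$ and $f$ are evaluated at $(t,Nt+s)$. Then
\[
\dot\beta/\beta=2e\cdot Ae+\frac{\tr\cL_A\tau}{\tr\tau}+\frac{\partial_tf}{N},
\]
so that $\Phi(A,\tau_{N,s})=0$ for all $s$ by \eqref{string} when $N$ is large. By periodicity, the shift $Nt$ does not affect $\int_0^1\tau_{N,s}\,ds$, and so this integral is $\tau+O(1/N)$ in $C^1(I)$. For fixed $N$ its Riemann sums converge in $C^1(I)$. Subadditivity and \eqref{crude} give $\Phi(A,\tau)=O(1/N)$.
\end{proof}

Proposition \ref{prop:B} follows from Lemmas \ref{lem:insert} and \ref{lem:trace}.

\section{The proof of Theorems \ref{thm:strong} and \ref{thm:main}}\label{sec:realisation}

It remains to produce passive stresses from initial data. In \S\S\ref{sec:laws}--\ref{sec:springs} the viscosity $\nu>0$ is fixed, and motions need not start from the identity.

\subsection{Viscous fluids with memory}\label{sec:laws}
A \emph{law} $\cC$ assigns to a label $X$ and a continuous path $F\colon I\to GL(3)$ a path $\cC(X,F)$ of symmetric matrices, whose value at time $t$ depends only on $X$ and $F|_{[0,t]}$. For each $m\ge0$ we require $\cC$ to be smooth as a map from labels and $C^m$ paths to $C^m$ paths, with derivatives bounded on bounded sets. Here a set of paths is called bounded if both $F$ and $F^{-1}$ are bounded on it. The laws below are obtained by solving linear ordinary differential equations and applying smooth functions, and so they have these properties.

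We say that laws converge if, for $m=0$, they converge uniformly on bounded sets together with their first derivatives in $(X,F)$. A motion \emph{obeys} the law $\cC$ if
\begin{equation}\label{law}
D_tu-\nu\Delta u+\nabla p=\dive\tau,\qquad\tau=F\,\cC(X,F(X,\cdot))\,F^T.
\end{equation}
If $B(X)$ is divergence-free, a motion obeying the law $B\otimes B$ gives a solution $(u,FB)$ of \eqref{MHD1}--\eqref{MHD3} with $\mu=0$. The following lemma is proved in the Appendix.

\begin{lem}\label{lem:stability}
Let $\cC_\lambda$ be laws such that $|\cC_\lambda|+|D_F\cC_\lambda|+\lambda^{-1}|\nabla_X\cC_\lambda|=O(1)$ on bounded sets of continuous paths as $\lambda\to\infty$. Let the motions $\bar\phi_\lambda$ satisfy \eqref{law} with the law $\cC_\lambda$ and an additional force $\dive R$. Assume that
\[
|\bar u|+|\nabla\bar u|+|\bar F|+|\bar p|+\lambda|R|=O(1),\qquad|\nabla^2\bar u|+|\nabla\bar F|+|\nabla R|=O(\lambda).
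\]
Then for large $\lambda$ there are motions $\phi_\lambda$ obeying $\cC_\lambda$ on $I$ such that $\phi_\lambda-\bar\phi_\lambda\to0$ in $C^1(\T^3\times I)$.
\end{lem}

In particular, if $\phi$ obeys $\cC$ and $\cC_n\to\cC$, then $\phi$ is the $C^1$ limit of motions obeying $\cC_n$. To see this, take $\bar\phi=\phi$ and $R=F(\cC-\cC_n)F^T$, and let $\lambda$ tend to infinity slowly.

Our second use of Lemma \ref{lem:stability} is the homogenization of laminates. From now on $K=F^{-1}F^{-T}$, and $\langle\cdot\rangle$ is the mean over $y\in\R/\Z$.

\begin{lem}\label{lem:homog}
Let $j\in\{1,2,3\}$, and let $\cC(X,y,\epsilon,F)$ be a law depending smoothly on $y\in\R/\Z$ and $\epsilon\in[0,1]$. Let $\phi$ be a motion, and let $s(X,y,t)\perp e_j$ and $q(X,y,t)$ be smooth with $\langle s\rangle=0$. Put
\[
G=\Id+s\otimes e_j,\qquad\mathcal M=G\,\cC(X,y,0,FG)\,G^T.
\]
Suppose that $\phi$ solves the first equation in \eqref{law} with $\tau=F\langle\mathcal M\rangle F^T$, and that
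\begin{equation}\label{cell}
\nu K_{jj}\,\partial_ts+(\mathcal M-qK)e_j\quad\text{is independent of }y.
\end{equation}
Then for large $\lambda\in\N$ there are motions $\phi_\lambda$ obeying $\cC(X,\lambda X_j,1/\lambda,\cdot)$ such that, uniformly,
\[
\phi_\lambda\to\phi,\qquad\partial_t\phi_\lambda\to\partial_t\phi,\qquad\nabla\phi_\lambda-FG|_{y=\lambda X_j}\to0.
\]
\end{lem}

\begin{proof}
Let $\partial_y^2S=s$ with $\langle S\rangle=0$. For each $t$, let $\psi(\cdot,t)$ be the time-one map of the divergence-free field
\[
\lambda^{-2}\curl_X\big(S(X,\lambda X_j,t)\times e_j\big)=\lambda^{-1}\partial_yS+O(\lambda^{-2}).
\]
Along this field both $X$ and $y=\lambda X_j$ change at the rate $O(\lambda^{-1})$, and the equations for $(X,y)$ depend smoothly on $1/\lambda$. Hence $\psi^{\pm1}(X)=X\pm\lambda^{-1}\partial_yS$ up to $\lambda^{-2}$ times a profile, and $\nabla\psi=G+O(\lambda^{-1})$.

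Put $\bar\phi=\phi\circ\psi$ and $\bar p=p+q-\langle q\rangle$. Let $\bar u$ and $\bar\tau$ be the velocity and the stress of $\bar\phi$. With respect to the motion $\phi$, the field $\lambda(\bar u-u)$ is a profile. The acceleration of $\bar\phi$ is a profile which equals $D_tu$ at $\epsilon=0$. The total stress $\Pi=\bar\tau-\bar p\,\Id+\nu\nabla\bar u$ is a profile which at $\epsilon=0$ equals
\[
\Pi_0=F\mathcal MF^T-\bar p\,\Id+\nu\nabla u+\nu F\partial_ts\otimes F^{-T}e_j.
\]
By \eqref{cell}, $\Pi_0F^{-T}e_j$ is independent of $y$. Thus $\dive\Pi$ contains no term of order $\lambda$. It is a profile with mean $\dive\langle\Pi_0\rangle=D_tu$.

The error in the equation for $\bar\phi$ is therefore a profile with zero mean in $y$. Its integral is $\frac{d}{dt}\int\bar u$. By \eqref{meanzero}, applied along the flow defining $\psi$, the difference $\bar\phi-\phi$ has mean zero, so that $\int\bar u=\int u$ is constant. Lemma \ref{lem:antidiv} writes the error as $\dive R$, and Lemma \ref{lem:stability} applies.
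\end{proof}

\subsection{Replacing springs by initial data}\label{sec:springs}
A \emph{spring} is a term $c(X,t)\,a\otimes a$ with $c$ smooth and $a\in\Z^3$ primitive. It is \emph{timed} if $c>0>\partial_tc$, and \emph{static} if $c$ is the square of a smooth function of $X$.

In this subsection each motion comes with a divergence-free field $B(X)$. We say that such motions converge if the velocities converge uniformly, while the stresses and the magnetic fields $FB$ converge in $C(I;H^{-1})$ as functions of $(x,t)$. In Lemma \ref{lem:homog} the velocities and the stresses converge in this sense, as one sees by pulling test functions back to the labels.

\begin{lem}\label{lem:spring}
Suppose $\phi$ obeys the law $B\otimes B+C+c\,a\otimes a$, where $C(X,t)$ is smooth and symmetric and $c\,a\otimes a$ is a timed or static spring. Then $\phi$ is a limit of motions obeying laws $B'\otimes B'+C+C'$, where $B'$ is divergence-free and $C'$ is a finite sum of static springs. If the given spring is static, then $C'=0$.
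\end{lem}

\begin{proof}
After a linear change of labels in $SL(3,\Z)$ we have $a=e_3$. We build two nested laminates and then choose their parameters.

\emph{Step 1: the inner laminate.} Let $\beta(X)$ and $\zeta_0(X)$ be smooth, and let $M=B\otimes B+\tilde C$ with $\tilde C(X,t)$ smooth and symmetric. Given a path $F$, define $\zeta$ and $\ell$ by
\begin{equation}\label{inner}
\nu K_{22}\dot\zeta+M_{22}\zeta+\beta B_2=0,\quad\zeta(0)=\zeta_0,\qquad\ell=\beta^2+2\beta B_2\zeta+M_{22}\zeta^2.
\end{equation}
We claim that a motion obeying the law $M+\ell\,e_3\otimes e_3$ is a limit of motions obeying laws $B_\lambda\otimes B_\lambda+\tilde C$. Take a smooth periodic $h(y)$ with $\langle h'^2\rangle=1$, and put
\[
B_\lambda=B-\lambda^{-1}\curl_X\big(\beta h(\lambda X_2)e_1\big)=B+\beta h'(\lambda X_2)e_3+O(\lambda^{-1}).
\]
We apply Lemma \ref{lem:homog} with $j=2$, $s=\zeta h'e_3$ and $q=0$. Here
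\[
\mathcal Me_2=Me_2+(\beta B_2+M_{22}\zeta)h'e_3,\qquad\langle\mathcal M\rangle=M+\ell\,e_3\otimes e_3,
\]
so \eqref{cell} follows from \eqref{inner}. The magnetic fields converge since $\langle G(B+\beta h'e_3)\rangle=B$.

\emph{Step 2: the outer laminate.} Let $J=[1/3,2/3]$ and fix $\chi\in C_c^\infty(0,1)$ with $\chi=1$ on $J$. The construction depends on numbers $\gamma,\gamma'\ge0$, $L\ge1$ and $\theta\in(0,1)$, on a function $\sigma\in C_c^\infty(0,1)$ which has mean zero and is positive on $J$, and on smooth functions $\hat\beta(X,\eta)$, $\hat\zeta_0(X,\eta)$ supported in $\eta\in J$. We regard all these as periodic functions of $y$ by setting $\eta=y/\theta$ for $0\le y<1$. Put
\[
M^0=B\otimes B+C,\qquad M=M^0+\chi^2(\gamma\,e_1\otimes e_1+\gamma'e_2\otimes e_2).
\]
Given a path $F$, let $s$ solve the linear equation
\begin{equation}\label{outer}
\nu K_{11}\dot s=\langle f\rangle-f,\quad f=M_{11}s+\gamma\chi^2\Big(e_1-\frac{Ke_1}{K_{11}}\Big),\qquad s(0)=L\sigma e_2.
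\end{equation}
Then $s\perp e_1$ and $\langle s\rangle=0$. Let $G=\Id+s\otimes e_1$. Let $\hat\zeta$ and $\hat\ell$ be given by \eqref{inner} for the data $M,\hat\beta,\hat\zeta_0$ and the path $FG$. This means that $K_{22}$ is replaced by
\[
K_{22}'=(e_2-s_2e_1)\cdot K(e_2-s_2e_1).
\]
The data $\theta^{-1/2}\hat\beta$ and $\theta^{-1/2}\hat\zeta_0$ give $\ell=\hat\ell/\theta$. We apply Lemma \ref{lem:homog}, with $j=1$ and $q=\gamma\chi^2/K_{11}$, to the corresponding law $M+\ell\,e_3\otimes e_3$. Since $(\mathcal M-qK)e_1=M^0e_1+f$, condition \eqref{cell} follows from \eqref{outer}. The averaged law is
\begin{equation}\label{averaged}
\langle GMG^T\rangle+\Big(\int_J\hat\ell\,d\eta\Big)e_3\otimes e_3.
\end{equation}
Also $\langle GB\rangle=B$. By Lemma \ref{lem:homog} and then Step 1, every motion obeying \eqref{averaged} is a limit of motions obeying laws $B'\otimes B'+C+C'$. Here $C'$ is $M-M^0$ evaluated at $y=\lambda X_1$, which is a sum of two static springs.

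By the remark after Lemma \ref{lem:stability}, it now suffices to show that $\phi$ obeys a law in the closure of the laws \eqref{averaged}.

\emph{Step 3: thin and strongly sheared layers.} The functions in \eqref{outer} are constant for $\theta\le y<1$, so that $\langle f\rangle=(1-\theta)f|_{\eta=1}+\theta\int_0^1f\,d\eta$. Thus \eqref{outer} is a linear differential equation for continuous functions of $\eta\in[0,1]$, and it depends smoothly on $\theta\in[0,1)$. As $\theta\to0$, the laws \eqref{averaged} converge to
\[
M^0+\Big(\int_J\hat\ell\,d\eta\Big)e_3\otimes e_3,
\]
where $\hat\ell$ is computed with $\theta=0$. For $\theta=0$ both $s$ and $f$ vanish at $\eta=1$, and hence $\langle f\rangle=0$. Define
\[
W(t)=\int_0^t\frac{dt'}{\nu K_{11}},\qquad V(t)=\int_0^t\frac{M^0_{11}}{\nu K_{11}}\,dt'.
\]
For $\eta\in J$ we have $s_2=L\sigma e^{-\gamma W-V}+\tilde s$, where $\tilde s$ is independent of $L$ and $\gamma'$. Therefore, for $\eta\in J$ and together with derivatives in $(X,F)$,
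\begin{equation}\label{winding}
L^{-2}K_{22}'\to K_{11}\sigma^2e^{-2\gamma W-2V}>0\qquad\text{as }L\to\infty.
\end{equation}

Suppose that the spring is static, $c=\beta_0(X)^2$. We take $\gamma=\gamma'=0$, $\hat\zeta_0=0$ and $\hat\beta=\beta_0(X)\psi(\eta)$ with $\int\psi^2=1$. By \eqref{inner} and \eqref{winding}, $\hat\zeta\to0$ and $\int\hat\ell\,d\eta\to c$ as $L\to\infty$, together with derivatives. This proves the lemma in the static case.

\emph{Step 4: timed springs.} Let $\bar W(X,t)$ be the value of $W$ for the given motion $\phi$. Then $\partial_t\bar W>0$. We define a positive function $m(X,r)$ for $0\le r\le\bar W(X,T)$ by $m(X,\bar W)=-\partial_tc/\partial_t\bar W$. We extend $\sqrt m$ to a smooth compactly supported function on $\T^3\times\R$ in such a way that $\int_{\bar W(X,T)}^\infty m\,dr<c(X,T)$. Then
\[
c(X,t)=c_\infty(X)+\int_{\bar W(X,t)}^\infty m(X,r)\,dr,\qquad c_\infty>0.
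\]
The spring $c_\infty e_3\otimes e_3$ is static. We include it in $M^0$, and in the end count it as a part of $C'$. Thus $\phi$ obeys the law
\begin{equation}\label{target}
M^0+\Big(\int_W^\infty m(X,r)\,dr\Big)e_3\otimes e_3.
\end{equation}

Let $r=r(\eta)$ be increasing and affine, with $r(J)$ containing the support of $m(X,\cdot)$ for all $X$. For $\gamma>0$ we choose
\[
\gamma'=L^2,\qquad\sigma=\gamma^{-1/2}e^{\gamma r}\ \text{ on }J,\qquad\hat\beta=0,\qquad L^2\hat\zeta_0^2=m(X,r)\exp(-e^{-2\gamma r})\,\frac{dr}{d\eta}.
\]
Then $\hat\ell=M_{22}\hat\zeta_0^2\exp\big(-2\int_0^tM_{22}/(\nu K_{22}')\big)$, and $M_{22}=M^0_{22}+L^2$ on $J$. By \eqref{winding}, as $L\to\infty$,
\[
\int_J\hat\ell\,d\eta\to\int_\R m(X,r)\exp(-e^{-2\gamma r}Z)\,dr,\qquad Z=1+2\gamma\int_0^t\dot We^{2\gamma W+2V}dt'.
\]
Writing $Z=e^{2\gamma\Theta}$, we see that the limit equals $g_\gamma(X,\Theta)$, where
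\[
g_\gamma(X,\Theta)=\int_\R m(X,\Theta+r)\exp(-e^{-2\gamma r})\,dr.
\]
As $\gamma\to\infty$, the last factor tends boundedly to the indicator function of $r>0$. Hence $g_\gamma(X,\Theta)\to\int_\Theta^\infty m\,dr$ locally uniformly, with all derivatives. Furthermore, an integration by parts gives
\[
e^{2\gamma(\Theta-W)}=e^{2V}-\int_0^te^{-2\gamma(W(t)-W(t'))}\,\partial_{t'}e^{2V(t')}\,dt'.
\]
On a bounded set of paths, $W(t)-W(t')\gtrsim t-t'$, while the first derivatives of this difference in $(X,F)$ are $O(t-t')$. The integral and its first derivatives are therefore $O(1/\gamma)$. Taking logarithms, we find that the same is true of $\Theta-W$. Thus the laws $M^0+g_\gamma(X,\Theta)\,e_3\otimes e_3$ converge to \eqref{target}.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Proposition \ref{prop:C}]
For small $\nu$ the stress $\tau^\nu=\tau-\nu(\nabla u+\nabla u^T)$ is passive. Write $\tau^\nu=FCF^T$. The motion of the subsolution then obeys the law $B\otimes B+C$. We apply Lemma \ref{lem:nash} to $-\partial_tC$ and to $C(\cdot,T)$, with a common family of vectors, and integrate in time. This shows that $C$ is a finite sum of timed springs.

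By Lemma \ref{lem:spring} we replace the timed springs one at a time by static ones, and then remove the static springs one at a time. There are finitely many steps, and each has an arbitrarily small error. We obtain a smooth solution of \eqref{MHD1}--\eqref{MHD3} on $I$ with $\mu=0$ for which the left-hand side of \eqref{conv} is $O(\nu)$.

Finally, consider the solution with the same initial datum and $\mu>0$. The difference of the two solutions satisfies the usual $H^3$ energy inequality, with a source of size $O(\mu)$ and constants independent of $\mu$. For small $\mu$ the resistive solution is therefore smooth on $I$, and it converges to the non-resistive one in $C(I;H^3)$ as $\mu\to0$. This determines $\mu_\nu$. For the remaining values of $\nu$ we take zero data.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \eqref{energy}, the subsolution $(u,b,\tau+\epsilon(T+1-t)\Id)$ satisfies the assumptions of Proposition \ref{prop:A} for every $\epsilon>0$. By Propositions \ref{prop:A} and \ref{prop:B}, $(u,b,\tau)$ is a limit of passive subsolutions. We apply Proposition \ref{prop:C} to the $n$th of them, letting $n=n(\nu)$ tend to infinity slowly enough as $\nu\to0$.
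\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:strong} and Corollary \ref{cor:weak}]
The energy of an ideal limit of smooth solutions is a uniform limit of non-increasing functions, so it is non-increasing.

Conversely, let $(u,b)$ be a frozen-in solution with energy $\mathcal E$, and let $E\ge\mathcal E$ be continuous and non-increasing. Take $(u_n,b_n,\tau_n)$ as in Definition \ref{def:sub}. After adding $(\tau_n:\tau_n+n^{-2})^{1/2}\Id$, we may assume that $\tau_n>0$. Choose smooth non-increasing functions $E_n\to E$ uniformly such that
\[
k_n(t):=\tfrac13\Big(2E_n-\int\big(|u_n|^2+|b_n|^2+\tr\tau_n\big)\,dx\Big)\ge0.
\]
Theorem \ref{thm:main} applies to $(u_n,b_n,\tau_n+k_n\Id)$. A diagonal choice gives smooth solutions $(u^j,b^j)$ with positive $\nu_j,\mu_j\to0$ such that, uniformly in $t$,
\[
u^j\to u\ \text{ in }L^2,\qquad b^j\to b\ \text{ in }H^{-1},\qquad\|b^j\|_{L^2}^2\to\|b\|_{L^2}^2+2(E-\mathcal E).
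\]
Since $b(I)$ is compact in $L^2$, it follows that $\|b^j-b\|_{L^2}^2\to2(E-\mathcal E)$ uniformly. The choice $E=\mathcal E$ proves Theorem \ref{thm:strong}. The choice $E=\max\mathcal E$ proves the first claim of Corollary \ref{cor:weak}.

For the second claim, $\partial_tu+\dive(u\otimes u-b\otimes b)$ has mean zero, and so it equals $\dive\tau$ for a smooth symmetric $\tau$. Theorem \ref{thm:main} applies to $(u,b,\tau+M(T+1-t)\Id)$ when $M$ is large.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:euler}]
Necessity follows by passing to the limit in \eqref{MHD1} and in the energy. For sufficiency we only need to check that $(u,0)$ is frozen-in. The rescaled solutions $v(x,t)=(1-\delta)u(x,(1-\delta)t+\delta T/2)$ are defined in a neighbourhood of $I$ and tend to $u$ in $C(I;L^2)$ as $\delta\to0$. Mollifying in space and time gives subsolutions $(v_\epsilon,0,v_\epsilon\otimes v_\epsilon-(v\otimes v)_\epsilon)$. Since $v$ is continuous with values in $L^2$, we have $v_\epsilon\to v$ in $C(I;L^2)$, and the stresses tend to zero in $C(I;L^1)$.
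\end{proof}

\appendix
\section{Stability of approximate solutions}

We prove Lemma \ref{lem:stability} and drop the index $\lambda$. Implicit constants may depend on $\nu$, $T$ and the assumed bounds, but not on $\lambda$. We write $\|\cdot\|$ for the norm of $L^{12}(\T^3)$ and $\|\cdot\|_t$ for that of $L^{12}(\T^3\times(0,t))$. Pressures have mean zero, and $\mathbb P$ is the Leray projection.

We use the maximal regularity of the heat equation \cite[Chapter IV]{LSU} in two forms. If $\partial_tv-\nu\Delta v=\mathbb Pf$, then
\begin{equation}\label{max2}
\|\partial_tv\|_t+\|\nabla^2v\|_t+\sup_{[0,t]}\|v\|_{W^{1,12}}\lesssim\|f\|_t+\|v(0)\|_{W^{2,12}}.
\end{equation}
If moreover $f=\dive N$ and $v(0)=0$, then
\begin{equation}\label{max1}
\|\nabla v\|_t+\sup_{[0,t]}\|v\|\lesssim\|N\|_t.
\end{equation}

Let $\phi$ be the solution of \eqref{law} with the same initial position and velocity as $\bar\phi$. Its local existence is standard. One iterates the map that sends $u$ to the solution of the heat equation with right-hand side $\mathbb P\dive(\tau-u\otimes u)$. Since $F$ is obtained from $\nabla u$ by an integration in time, on a short interval this map preserves a ball in the norm of \eqref{max2} and contracts in the norm of \eqref{max1}. In the differentiated equations the highest derivatives enter linearly. The solution is therefore smooth, and can be continued, as long as the norm of $u$ in \eqref{max2} stays finite. Thus we only need a priori estimates.

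Define
\[
\Psi=\phi\circ\bar\phi^{-1},\qquad\Gamma=(\nabla\Psi)^{-1},\qquad w=u\circ\Psi-\bar u,\qquad q=p\circ\Psi-\bar p,
\]
and $E(X,t)=\sup_{[0,t]}|F-\bar F|(X,\cdot)$, viewed as a function of $x=\bar\phi(X,t)$. For a small fixed $\delta>0$, we work on a time interval on which
\begin{equation}\label{boot}
E\le\delta,\qquad|w|\le1,\qquad|q|\le1,\qquad\int_0^t\|\nabla w\|_{L^\infty}\le1.
\end{equation}
We will show that the four quantities in \eqref{boot} are $O(\lambda^{-1/4})$. At $t=0$ the first, second and fourth vanish, and the estimate for $q$ below applies directly. A continuity argument then proves the lemma.

\subsection{The low norm}
Pull \eqref{law} back by the volume-preserving map $\Psi$ and subtract the equation for $\bar\phi$. This gives
\[
\partial_tw-\nu\Delta w+\nabla q=\dive(N-w\otimes\bar u),
\]
where
\[
N=(\tau\circ\Psi)\Gamma^T-\bar\tau-(\bar p+q)(\Gamma^T-\Id)+\nu\nabla(\bar u+w)(\Gamma\Gamma^T-\Id)-R.
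\]
The condition $\dive u=0$ takes the two forms
\[
\dive w=\dive\big((\Id-\Gamma)(\bar u+w)\big)=\tr\big(\nabla(\bar u+w)(\Id-\Gamma)\big).
\]
The bounds on the law give $|\tau\circ\Psi-\bar\tau|+|\Gamma-\Id|\lesssim E$. Hence
\[
|N|+|\dive w|\lesssim E+\delta|\nabla w|+\lambda^{-1},\qquad\|w-\mathbb Pw\|\lesssim\|E\|,
\]
and $\|\nabla(w-\mathbb Pw)\|\lesssim\|\dive w\|$. Since $\partial_t(F-\bar F)=(\nabla w\circ\bar\phi)\bar F$, we also have $\|E(t)\|\lesssim\|\nabla w\|_t$. We apply \eqref{max1} to $\mathbb Pw$. The function $Y(t)=\|\nabla w\|_t+\sup_{[0,t]}\|w\|$ then satisfies
\[
Y(t)\lesssim\lambda^{-1}+\delta Y(t)+\|Y\|_{L^{12}(0,t)}.
\]
For small $\delta$, Gronwall's inequality yields
\begin{equation}\label{low}
Y(t)+\|E(t)\|\lesssim\lambda^{-1}.
\end{equation}

\subsection{The high norm}
We differentiate $\partial_tF=(\nabla u\circ\phi)F$ in $X$ and use \eqref{boot}. Together with the bounds on the law, this shows that along each trajectory
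\[
|\nabla\tau|+|\nabla F|\lesssim\lambda+\sup_{[0,t]}|\nabla F|\lesssim\lambda+\int_0^t|\nabla^2u|\circ\phi\,dt'.
\]
Thus $\|\nabla\tau(t)\|+\|\nabla F(t)\|\lesssim\lambda+\|\nabla^2u\|_t$. Moreover, $\|u\cdot\nabla u\|_t\lesssim1$ by \eqref{boot} and \eqref{low}. Now \eqref{max2} and Gronwall's inequality bound the norm of $u$ in \eqref{max2} by $O(\lambda)$. In particular, the solution can be continued as long as \eqref{boot} holds.

At each time, the functions $w$, $F-\bar F$, $\tau\circ\Psi-\bar\tau$ and $R$ are therefore $O(\lambda^{-1})$ in $L^{12}$ and $O(\lambda)$ in $W^{1,12}$. By the chain rule, the same holds for $\nabla w$ when the norms are integrated in time. The interpolation inequality
\[
\|f\|_{C^{1/12}}\lesssim\|f\|^{2/3}\|f\|_{W^{1,12}}^{1/3}
\]
shows that the first four functions are $O(\lambda^{-1/3})$ in $C^{1/12}$, and that $\int_0^t\|\nabla w\|_{L^\infty}\lesssim\lambda^{-1/3}$.

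\subsection{The pressure}
Let $S=\tau-u\otimes u$ and $\bar S=\bar\tau+R-\bar u\otimes\bar u$. Then $p=\Delta^{-1}\dive\dive S$, that is,
\[
p(x)=\int_{\T^3}\mathcal K(x-y):\big(S(y)-S(x)\big)\,dy,
\]
and the same formula relates $\bar p$ to $\bar S$. Here $\mathcal K$ is the Hessian of the Green's function away from the origin, so that $|\mathcal K(z)|+|z||\nabla\mathcal K(z)|\lesssim|z|^{-3}$. In particular,
\[
|\mathcal K(\Psi(x)-\Psi(y))-\mathcal K(x-y)|\lesssim\|\nabla\Psi-\Id\|_{L^\infty}|x-y|^{-3}.
\]
We change variables by $\Psi$ in the formula for $p$. Since $\|\bar S\|_{C^{1/12}}\lesssim\lambda^{1/12}$, we obtain
\[
\|q\|_{L^\infty}\lesssim\|S\circ\Psi-\bar S\|_{C^{1/12}}+\|\nabla\Psi-\Id\|_{L^\infty}\|\bar S\|_{C^{1/12}}\lesssim\lambda^{-1/4}.
\]
This improves all the bounds in \eqref{boot} for large $\lambda$, so the solution exists on $I$. Finally, $\partial_t(\phi-\bar\phi)=w\circ\bar\phi$ and $F-\bar F$ tend to zero uniformly, and $\phi=\bar\phi$ at $t=0$. \qed

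\begin{thebibliography}{99}

\bibitem{BTW} C. Bardos, E. S. Titi and E. Wiedemann, \emph{The vanishing viscosity as a selection principle for the Euler equations: the case of 3D shear flow}, C. R. Math. Acad. Sci. Paris \textbf{350} (2012).

\bibitem{BBV} R. Beekie, T. Buckmaster and V. Vicol, \emph{Weak solutions of ideal MHD which do not conserve magnetic helicity}, Ann. PDE \textbf{6} (2020).

\bibitem{BDL} E. Bru\`e and C. De Lellis, \emph{Anomalous dissipation for the forced 3D Navier--Stokes equations}, Comm. Math. Phys. \textbf{400} (2023).

\bibitem{BDSV} T. Buckmaster, C. De Lellis, L. Sz\'ekelyhidi Jr. and V. Vicol, \emph{Onsager's conjecture for admissible weak solutions}, Comm. Pure Appl. Math. \textbf{72} (2019).

\bibitem{BV} T. Buckmaster and V. Vicol, \emph{Nonuniqueness of weak solutions to the Navier--Stokes equation}, Ann. of Math. \textbf{189} (2019).

\bibitem{CP} A. Cheskidov and Q. Peng, \emph{Anomalous dissipation at Onsager-critical regularity}, arXiv:2512.24568.

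\bibitem{DS} S. Daneri and L. Sz\'ekelyhidi Jr., \emph{Non-uniqueness and h-principle for H\"older-continuous weak solutions of the Euler equations}, Arch. Ration. Mech. Anal. \textbf{224} (2017).

\bibitem{DLS} C. De Lellis and L. Sz\'ekelyhidi Jr., \emph{On admissibility criteria for weak solutions of the Euler equations}, Arch. Ration. Mech. Anal. \textbf{195} (2010).

\bibitem{DLS2} C. De Lellis and L. Sz\'ekelyhidi Jr., \emph{Dissipative continuous Euler flows}, Invent. Math. \textbf{193} (2013).

\bibitem{EPP} A. Enciso, J. Pe\~nafiel-Tom\'as and D. Peralta-Salas, \emph{H\"older continuous dissipative solutions of ideal MHD with nonzero helicity}, arXiv:2507.23749.

\bibitem{FL} D. Faraco and S. Lindberg, \emph{Proof of Taylor's conjecture on magnetic helicity conservation}, Comm. Math. Phys. \textbf{373} (2020); arXiv:1806.09526.

\bibitem{FLS1} D. Faraco, S. Lindberg and L. Sz\'ekelyhidi Jr., \emph{Bounded solutions of ideal MHD with compact support in space-time}, Arch. Ration. Mech. Anal. \textbf{239} (2021).

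\bibitem{FLS2} D. Faraco, S. Lindberg and L. Sz\'ekelyhidi Jr., \emph{Magnetic helicity, weak solutions and relaxation of ideal MHD}, Comm. Pure Appl. Math. \textbf{77} (2024).

\bibitem{Gal} G. P. Galdi, \emph{An introduction to the mathematical theory of the Navier--Stokes equations: steady-state problems}, 2nd ed., Springer, 2011.

\bibitem{GS} M. Giardi and L. Sz\'ekelyhidi Jr., \emph{Onsager's conjecture for ideal magnetohydrodynamics}, arXiv:2609.19506.

\bibitem{HSB} D. N. Hosking, A. A. Schekochihin and S. A. Balbus, \emph{Elasticity of tangled magnetic fields}, J. Plasma Phys. \textbf{86} (2020).

\bibitem{Kato} T. Kato, \emph{Perturbation theory for linear operators}, 2nd ed., Springer, 1976.

\bibitem{KLST} K. Koumatos, C. Lattanzio, S. Spirito and A. E. Tzavaras, \emph{Existence and uniqueness for a viscoelastic Kelvin--Voigt model with nonconvex stored energy}, arXiv:2012.10344.

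\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov and N. N. Ural'tseva, \emph{Linear and quasi-linear equations of parabolic type}, Amer. Math. Soc., 1968.

\bibitem{LZZ} Y. Li, Z. Zeng and D. Zhang, \emph{Non-uniqueness of weak solutions to 3D magnetohydrodynamic equations}, J. Math. Pures Appl. \textbf{165} (2022).

\bibitem{MC} G. W. Milton and A. V. Cherkaev, \emph{Which elasticity tensors are realizable?}, J. Eng. Mater. Technol. \textbf{117} (1995).

\bibitem{MS} S. Modena and L. Sz\'ekelyhidi Jr., \emph{Non-uniqueness for the transport equation with Sobolev vector fields}, Ann. PDE \textbf{4} (2018).

\bibitem{MSv} S. M\"uller and V. \v{S}ver\'ak, \emph{Convex integration for Lipschitz mappings and counterexamples to regularity}, Ann. of Math. \textbf{157} (2003).

\bibitem{Nash} J. Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math. \textbf{60} (1954).

\bibitem{OP} G. I. Ogilvie and M. R. E. Proctor, \emph{On the relation between viscoelastic and magnetohydrodynamic flows and their instabilities}, J. Fluid Mech. \textbf{476} (2003).

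\bibitem{SP} E. Sanchez-Palencia, \emph{Non-homogeneous media and vibration theory}, Lecture Notes in Physics 127, Springer, 1980.

\bibitem{Tay} J. B. Taylor, \emph{Relaxation of toroidal plasma and generation of reverse magnetic fields}, Phys. Rev. Lett. \textbf{33} (1974).

\end{thebibliography}

\end{document}
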